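# Ordinary eigenvarieties at irregular points: a multiplicity formula in all ranks, and the eigencurve without transcendence hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hecke module of ordinary forms on a definite unitary group of any rank $n$ at points where the local Galois characters at $p$ repeat. Under Taylor–Wiles and unobstructedness hypotheses, the dimension of the eigenspace is given by Weyl's formula for the centralizer of the local Galois representation. At a scalar point it is $\prod_{v\mid p}([F_v:\mathbb Q_p]+1)^{n(n-1)/2}$, both modulo $p$ and in characteristic zero. For the eigencurve we prove an unconditional determinantal $R=\mathbb T$ theorem at every irregular weight one cusp form, for every odd $p$, and we determine Ohta's cohomology there.

## 1. Introduction

A point of an ordinary eigenvariety carries an ordered list of characters of each decomposition group at $p$. It is *irregular* if some list has a repetition. The ordinary filtration then need not be unique, and the usual freeness theorems for Hecke modules fail.

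### 1.1 Previous results

* The eigencurve is smooth at regular weight one cusp forms (Bellaïche–Dimitrov [BD16]).
* At irregular ones, Betina–Dimitrov [BD21] (CM forms) and Betina–Maksoud–Pozzi [BMP] (the other forms) find four étale branches. The latter deduce that Ohta's cohomology is not free and has multiplicity two. These results assume that certain $p$-adic regulators are nonzero. This is known when the projective image is a Klein four-group. In general it is deduced from open transcendence conjectures.
* Modulo $p$, for $\mathrm{GL}_2/\mathbb Q$ with scalar Frobenius, Wiese [Wi] showed that multiplicity one fails. Calegari–Geraghty [CG] proved multiplicity two at minimal level, using Snowden's deformation rings [Sn].
* In higher rank, Breuil–Herzig [BH] and Enns [En] study ordinary multiplicities for generic, hence distinct, characters of $G_{\mathbb Q_p}$. Non-freeness of other kinds is known at critical points for $U(3)$ [HHS], and from ramification away from $p$ [Ma1, Ma2].

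I know of no earlier computation of ordinary multiplicities at irregular points for $n>2$.

### 1.2 The multiplicity formula

Let $p$ be odd and $n\ge2$. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with integers $\mathcal O$ and residue field $\mathbb F$. Let $F$ be a CM field such that $\zeta_p\notin F$ and $F/F^+$ is unramified at all finite places and split above $p$. Let $G=\{g: g\,{}^t\bar g=1\}$ be the definite unitary group in $n$ variables over $\mathcal O_{F^+}$.

Fix a finite set $\Sigma$ of split places of $F^+$ containing those above $p$. Choose a place of $F$ above each, again written $v$, so that $G(F_v^+)=\mathrm{GL}_n(F_v)$. Write $G_v$ for the decomposition group, and $d_v=[F_v:\mathbb Q_p]$ for $v\mid p$. The tame level $U^p$ is $G(\mathcal O_v)$ outside $\Sigma$. At $v\in\Sigma$, $v\nmid p$, it consists of the integral matrices with last row $\equiv(0,\dots,0,1)\bmod\varpi_v^{a_v}$.

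Let $M$ be Hida's module, the Pontryagin dual of the ordinary $E/\mathcal O$-valued forms of tame level $U^p$. Let $\mathbb T$ be the Hecke algebra generated on it by the unramified operators at split places and by the diagonal torus at $p$. Fix a maximal ideal $\mathfrak m$ whose Galois representation $\bar r$ has adequate image on $G_{F(\zeta_p)}$ [Th12]. For $p\geq 2n+2$, absolute irreducibility on $G_{F(\zeta_p)}$ suffices.

A *point* is an $\mathcal O$-algebra map $x:\mathbb T_{\mathfrak m}\to k$, where $k=\mathbb F$ or $k=E$. It need not be classical. It gives a representation $r_x:G_F\to\mathrm{GL}_n(k)$. For $v\mid p$, the torus eigenvalues give an ordering $\chi_{v,1},\dots,\chi_{v,n}$ of the constituents of $r_x|_{G_v}$. The fibre $M\otimes_xk$ is dual to the space of ordinary mod $p$, or $p$-adic, eigenforms with eigenvalues $x$.

**Theorem A.** *Suppose that*

* *(a) $r_x|_{G_v}$ is semisimple for $v\mid p$;*
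* *(b) $H^0(G_v,\operatorname{ad}r_x(1))=0$ for $v\in\Sigma$;*
* *(c) $r_x$ has conductor exponent $a_v$ at each $v\in\Sigma$, $v\nmid p$.*

*Let $\mathcal M_v$ be the explicit module of §2 attached to $d_v$ and the pattern of equalities among the $\chi_{v,a}$. Then the completion of $M$ at $x$ is obtained by completing $\bigotimes_{v\mid p}\mathcal M_v$ at the origin, adjoining formal variables, and dividing by a regular sequence. Moreover*

$$\dim_k M\otimes_xk=\prod_{v\mid p}\ \prod_{\substack{a<b\\ \chi_{v,a}=\chi_{v,b}}}\left(1+\frac{d_v\,(b-a)}{\#\{c:\ a<c\le b,\ \chi_{v,c}=\chi_{v,a}\}}\right).\tag{1}$$

*In particular, $M$ is locally free at $x$ if and only if $x$ is not irregular. If every $r_x|_{G_v}$, $v\mid p$, is scalar, the dimension is $\prod_{v\mid p}(d_v+1)^{n(n-1)/2}$.*

Conditions (a) and (b) are automatic when $k=E$ and $r_x$ is a twist of an Artin representation.

For $k=\mathbb F$, Emerton's adjunction [Em] identifies (1) with the dimension of the space of maps from the corresponding principal series to the $\bar r$-eigenspace of mod $p$ automorphic forms. So this invariant of the mod $p$ Langlands program is purely local. For $\mathrm{GL}_3(\mathbb Q_p)$, the patterns $(\chi,\chi',\chi'')$, $(\chi,\chi,\chi')$, $(\chi,\chi',\chi)$, $(\chi,\chi,\chi)$ give local factors $1,2,3,8$.

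### 1.3 The eigencurve

Let $p$ be odd. Let $f$ be a cuspidal weight one newform of level $N$ prime to $p$, with Artin representation $\rho$. Suppose that $\rho(\mathrm{Frob}_p)=\alpha$ is scalar. Let $\mathcal T$ be the completed local ring of the eigencurve at $f_\alpha$. Let $\mathcal H$ be the completion there of the ordinary étale cohomology of the tower $X_1(Np^r)$, and let $\mathcal H^\pm$ be its eigenspaces for complex conjugation.

Let $\rho^u$, over $R_\rho$, be the universal characteristic zero deformation of $\rho$ unramified outside $Np$. Then $P=R_\rho[[U-\alpha]]$ is a power series ring in four variables (§6). Choose an arithmetic Frobenius $\phi$ and an inertia element $\tau$ at $p$ on which the cyclotomic character takes the values $1$ and $1+p$. Put

$$Z=\big(\rho^u(\phi)-U\ \big|\ \rho^u(\tau)-1\big)\in M_{2\times4}(P),$$

and let $I_2(Z)$ be its ideal of $2\times2$ minors.

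**Theorem B.** *With no further hypothesis:*

1. *$\mathcal T=P/I_2(Z)$. This ring has embedding dimension $4$ and Cohen–Macaulay type $3$, so it is never Gorenstein.*
2. *$\mathcal H^\pm\cong\operatorname{coker}Z$. Thus $\mathcal H^\pm$ is not free, the Artin representation has multiplicity exactly two in the fibre of $\mathcal H$, and Ohta's sequence (3) below does not split over $\mathcal T$.*
3. *The space of overconvergent weight one forms killed by $\mathfrak m_{\mathcal T}^2$ and with $a_1=a_p=0$ is canonically $H^1(\mathbb Q,\operatorname{ad}^0\rho)$.*
4. *The weight map has local degree at least $4$. Equality holds if and only if the groups $\mathrm{Sel}(\operatorname{ad}^0\rho,V^+)$ of [BMP] vanish for all lines $V^+$. This is the case if $f$ has real multiplication.*

Part 2 makes Theorem B of [BMP] unconditional, and gives the description of $\mathcal H^\pm$ asked for there. Part 3 is the isomorphism predicted in [DLR, Conj. 4.1], for forms killed by $\mathfrak m_{\mathcal T}^2$. These fill the generalized eigenspace exactly when the degree is four. I do not prove that the regulators of [BMP] are nonzero. By part 4, their conclusion of four étale branches itself implies a nonvanishing statement of that kind.

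### 1.4 Method

We identify the moduli space of ordinary flags with a vector bundle over a flag variety. Self-duality forces the patched module to be the module of sections of a square root of the canonical bundle. A vanishing theorem, valid in every characteristic, then counts its generators. We never need the ordinary deformation ring to be normal or Cohen–Macaulay.

Identifying a patched module through self-duality and divisor classes is Manning's idea [Ma1]. The weight estimate in §2 is modelled on Špenko–Van den Bergh [SV]. Section 6 uses the doubling idea of [Wi, CG] and equations of the kind found in [Sn, CS].

## 2. The half-canonical module

Let $A$ be a field or a discrete valuation ring, with residue field $k$. Fix $d\ge1$ and a colouring of $\{1,\dots,n\}$. Let $L\subset\mathrm{GL}_{n/A}$ be the group of matrices whose $(a,b)$ entry vanishes when $a$ and $b$ have different colours.

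Let $B$ be the upper triangular group and $B_L=B\cap L$. Write $\mathfrak g,\mathfrak b,\mathfrak l,\mathfrak b_L$ for the Lie algebras of $\mathrm{GL}_n,B,L,B_L$, and $\mathfrak t$ for the diagonal matrices. Put

$$\mathfrak e=\mathfrak l\oplus\mathfrak g^d,\qquad \mathfrak e^+=\mathfrak b_L\oplus\mathfrak b^d,\qquad \mathfrak s=\mathfrak t^{d+1},$$

$$\pi:\mathcal X=L\times^{B_L}\mathfrak e^+\longrightarrow\mathfrak e\times\mathfrak s,\qquad [g,e]\mapsto(g\cdot e,\operatorname{diag}e).$$

The map $\pi$ is projective, with fibre $L/B_L$ over the origin.

Consider the quiver whose vertices are the colours, with $d+\delta_{ij}$ arrows from $j$ to $i$. Then $\mathfrak e$ is its space of representations on the coloured module $A^n$. The scheme $\mathcal X$ classifies representations with a full flag of subrepresentations whose $a$-th quotient has the colour of $a$. That quotient is recorded by the $a$-th coordinate $s_a\in\mathbb A^{d+1}$ of $\mathfrak s$.

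As in [Ja], the roots of $B$ are taken to be negative. So $\Phi^+=\{e_b-e_a:a<b\}$. Let $\Phi_L^+$ be the positive roots of $L$, let $\rho_L$ be their half sum, and let $W_L$ be the Weyl group. Put

$$\lambda=d\sum_a(a-1)e_a .$$

Let $\mathcal L$ be the pullback to $\mathcal X$ of the line bundle of weight $\lambda$ on $L/B_L$, and define

$$\mathcal M=H^0(\mathcal X,\mathcal L).$$

This is a finitely generated graded $A[\mathfrak e\times\mathfrak s]$-module.

**Lemma 2.1.** *We have $\mathcal L^{2}\cong\omega_{\mathcal X/A}$. Let $C\subset\mathfrak e\times\mathfrak s$ be the locus where $s_a=s_b$ for some $a\ne b$ of the same colour. Then $\pi^{-1}C$ has codimension at least $2$, and $\pi$ is a closed immersion over the complement of $C$.*

*Proof.* The canonical bundle of $L/B_L$ has weight $-2\rho_L$. The line $\det(\mathfrak e^+)^*$ has weight $2\rho_L+d\sum_{\beta\in\Phi^+}\beta$. The sum is $2\lambda$, up to a character of $L$.

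The map $\mathcal X\to\mathfrak s$ is smooth, so each condition $s_a=s_b$ has codimension $d+1\geq2$.

Now take a point outside $C$ with values in a local ring, with underlying representation $V$. The $n$ prescribed rank one representations are residually non-isomorphic, so there are no nonzero maps between distinct ones. If $F_\bullet$ and $F'_\bullet$ are two flags above the point, then $F_a\to V/F_a'$ vanishes by dévissage. So the flags agree. Thus $\pi$ is a proper monomorphism outside $C$. ∎

**Theorem 2.2.** *We have $H^i(\mathcal X,\mathcal L)=0$ for $i>0$, and $\mathcal M$ is generated in degree zero. Hence the fibre of $\mathcal M$ at the origin over $k$ is $H^0((L/B_L)_k,\lambda)$, of dimension*

$$\prod_{\beta\in\Phi_L^+}\frac{\langle\lambda+\rho_L,\beta^\vee\rangle}{\langle\rho_L,\beta^\vee\rangle}.\tag{2}$$

*Proof.* By cohomology and base change in each graded piece, we may assume $A=k$. Put $S=k[\mathfrak e]$. We work in the derived category of $L$-equivariant $S$-modules, with

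$$\mathcal K=R\Gamma(\mathcal X,\mathcal L)=R\mathrm{Ind}_{B_L}^L(k[\mathfrak e^+]\otimes\lambda).$$

The linear form $h(\mu)=\sum_a a\mu_a$ is positive on $\Phi^+$. Call a weight $\mu$ *small* if $\mu=\lambda$ or $h(\mu)<h(\lambda)$. Any weight below a small one in the dominance order of $L$ is small. Let $\mathcal C$ be the category of finite-dimensional $L$-modules all of whose weights are small.

*Step 1. For $N\in\mathcal C$ we have $\operatorname{Hom}(N\otimes S,\mathcal K[i])=0$ for $i\neq0$. Every $L$-map $N\to\mathcal M$ lands in $k[\mathfrak s]\otimes H^0(L/B_L,\lambda)$.*

By adjunction,

$$R\operatorname{Hom}(N\otimes S,\mathcal K)=R\Gamma(B_L,\,N^*\otimes k[\mathfrak e^+]\otimes\lambda).$$

Each weight $\nu$ of the module on the right is zero or has $h(\nu)>0$. If $h(\nu)>0$ then $H^*(B_L,\nu)=0$, and $H^i(B_L,k)=0$ for $i>0$ [Ja, II.4.10]. This proves the vanishing.

All weights of $N^*\otimes(k[\mathfrak e^+]/k[\mathfrak s])\otimes\lambda$ have $h>0$. So every $B_L$-map $N\to k[\mathfrak e^+]\otimes\lambda$ lands in $k[\mathfrak s]\otimes\lambda$. Frobenius reciprocity gives the second assertion.

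*Step 2. $\mathcal K$ lies in the triangulated category generated by the $N\otimes S$ with $N\in\mathcal C$.*

The Koszul complex resolves $k[\mathfrak e^+]\otimes\lambda$ by the modules $\bigwedge^i(\mathfrak e/\mathfrak e^+)^*\otimes\lambda\otimes S$. By the tensor identity, it suffices to show that $H^j(L/B_L,\nu)\in\mathcal C$ for all $j$ and every weight $\nu$ of $\bigwedge^\bullet(\mathfrak e/\mathfrak e^+)^*\otimes\lambda$.

The multiset $\Psi$ of weights of $\mathfrak e/\mathfrak e^+$ consists of $\Phi_L^+$ and $d$ copies of $\Phi^+$. So $\nu+\rho_L$ lies in the set

$$\Omega=\Big\{\tfrac{d(n-1)}2\sum_a e_a+\tfrac12\sum_{\beta\in\Psi}\pm\beta\Big\}.$$

The group $W_L$ permutes the multiset of pairs $\{\pm\beta\}$, so it preserves $\Omega$. The unique maximum of $h$ on $\Omega$ is at $\lambda+\rho_L$, where all signs are $+$. Hence $w(\nu+\rho_L)-\rho_L$ is small for every $w\in W_L$.

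Choose $w$ with $w(\nu+\rho_L)$ dominant. By the strong linkage principle [Ja, II.6.13], or Bott's theorem in characteristic zero, all weights of $H^j(L/B_L,\nu)$ are at most $w(\nu+\rho_L)-\rho_L$. They are therefore small.

*Step 3. $\mathcal K$ is represented by a bounded complex with terms in $\mathcal P$, the category of direct summands of modules $N\otimes S$ with $N\in\mathcal C$ tilting.*

For a small dominant weight $\mu$, the indecomposable tilting module of highest weight $\mu$ lies in $\mathcal C$. It contains the simple module of highest weight $\mu$ once, and its other composition factors are lower [Ja, II.E]. By induction on $\mu$ and Step 2, $\mathcal K$ lies in the triangulated category generated by $\mathcal P$.

The representation $\mathfrak e$ is a sum of spaces $\operatorname{Hom}(V_i,V_j)$, where the $V_i$ are the colour summands of $k^n$. So $S$ has a good filtration, by the Cauchy filtration and the tensor product theorem [Ja, II.4.21]. For tilting modules $N,N'$ and $i>0$, [Ja, II.4.13] now gives

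$$\operatorname{Hom}(N\otimes S,N'\otimes S[i])=\operatorname{Ext}^i_L(N,N'\otimes S)=0.$$

Hence the homotopy category of bounded complexes over $\mathcal P$ embeds fully faithfully in the derived category. Its essential image is triangulated, so it contains $\mathcal K$.

*Step 4. Conclusion.* Let $F^\bullet$ be such a complex, with top term $F^j$. Suppose $j>0$. By Step 1, the map $F^j\to F^\bullet[j]$ given by the identity of $F^j$ is null-homotopic. So $F^{j-1}\to F^j$ is a split surjection. We may remove $F^j$ and replace $F^{j-1}$ by the kernel.

Repeating this, we obtain a complex in degrees $\le0$. The higher cohomology therefore vanishes, and $\mathcal M$ is a quotient of some $N\otimes S$ with $N\in\mathcal C$. By Step 1, $H^0(L/B_L,\lambda)$ generates $\mathcal M$ over $S\otimes k[\mathfrak s]$. Formula (2) is Weyl's dimension formula. ∎

## 3. The local model

Let $K/\mathbb Q_p$ have degree $d$. Take $(A,k)=(\mathcal O,\mathbb F)$ or $(E,E)$. Let $r_0=\chi_1\oplus\dots\oplus\chi_n$ be a sum of characters $G_K\to k^\times$ with $H^0(G_K,\operatorname{ad}r_0(1))=0$. Give $a$ and $b$ the same colour when $\chi_a=\chi_b$. Then $L$ is the centralizer of $r_0$.

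Let $P_K$ be the complete local $A$-algebra classifying a framed lift $r$ of $r_0$ together with lifts $\psi_a$ of the $\chi_a$. Let $Y_K$ be the projective $P_K$-scheme of $r$-stable full flags on whose $a$-th quotient $G_K$ acts by $\psi_a$.

**Proposition 3.1.** *There is an isomorphism $P_K\cong A[[\mathfrak e\times\mathfrak s]][[y_1,\dots,y_{n^2-\dim L}]]$ under which $Y_K$ is the base change of $\mathcal X$. In particular $Y_K$ is regular, of dimension $\dim A+n^2+dn(n+1)/2$.*

*Proof.* By local duality and the Euler characteristic formula, for colours $i,j$ we have

$$H^2(G_K,\chi_i\chi_j^{-1})=0,\qquad \dim H^1(G_K,\chi_i\chi_j^{-1})=d+\delta_{ij}.$$

Index cocycles $c_\gamma$ giving a basis of $\operatorname{Ext}^1(\chi_j,\chi_i)$ by the arrows $\gamma:j\to i$ of the quiver. Let $\mathcal A$ be the completed path algebra over $A$, with vertex idempotents $1_i$ and radical $J$. Then

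$$g\mapsto\sum_i\chi_i(g)1_i+\sum_\gamma c_\gamma(g)\gamma$$

is a homomorphism from $G_K$ to the units of $\mathcal A/(J^2+\mathfrak m_A\mathcal A)$. Lift it successively modulo $J^2,J^3,\dots$. Each obstruction lies in a sum of groups $H^2(G_K,\chi_i\chi_j^{-1})$, so it vanishes. We obtain a continuous homomorphism $G_K\to\mathcal A^\times$.

Evaluating on the universal quiver representations gives a lift $r'$ of $r_0$ over $A[[\mathfrak e]]$, and lifts $\psi'_a$ of the $\chi_a$ over $A[[\mathfrak s]]$. Let $y$ be a matrix of variables supported on the entries outside $\mathfrak l$. The tuple $((1+y)r'(1+y)^{-1},(\psi_a'))$ defines a map

$$P_K\to A[[\mathfrak e\times\mathfrak s]][[y]].$$

It is bijective on tangent spaces. Indeed, $\mathfrak e$ maps isomorphically to $H^1(G_K,\operatorname{ad}r_0)$, the variables $y$ account for the coboundaries, and $\mathfrak s$ maps isomorphically to $H^1(G_K,k)^n$. The target is a power series ring, so the map is an isomorphism.

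A flag of quiver subrepresentations is $r'$-stable with quotients $\psi_a'$. Applying $1+y$ therefore gives a closed immersion $\mathcal X_{P_K}\hookrightarrow Y_K$. Since $r_0$ is semisimple, every stable subspace is a sum of its isotypic parts. So the two schemes have the same closed points.

Take such a point, extending $k$ so that it is rational, and let $\mathfrak b'$ be the stabilizer of the flag in $\operatorname{ad}r_0$. Then $H^2(G_K,\mathfrak b')=0$. The tangent space of $Y_K\otimes_Ak$ at the point has dimension

$$\frac{n(n-1)}2+\dim Z^1(G_K,\mathfrak b')=\frac{n(n-1)}2+(d+1)\frac{n(n+1)}2=n^2+d\,\frac{n(n+1)}2 .$$

The completed local ring of $\mathcal X_{P_K}$ is a power series ring over $A$ in

$$(\dim L+d\dim\mathfrak b)+(n^2-\dim L)$$

variables, which is the same number. So the surjection of completed local rings is an isomorphism. Both schemes are proper over the local ring $P_K$, so they are equal. ∎

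## 4. Rigidity of self-dual modules

Take a finite product over $A$ of maps $\pi_v:\mathcal X_v\to\mathfrak e_v\times\mathfrak s_v$ as in §2, with $A=\mathcal O$ or $E$. Let $P$ be a power series ring over the completed local ring of the target at the origin. Let $\pi:Y\to\operatorname{Spec}P$ be the base change, and let $\mathcal L$ be the product of the $\mathcal L_v$.

The scheme $Y$ is regular and connected, hence integral. Let $X$ be its scheme-theoretic image. By Lemma 2.1, $Y\to X$ is birational.

**Proposition 4.1.** *Let $N$ be a maximal Cohen–Macaulay module of generic rank one on $X$. Suppose that $N\cong\operatorname{Ext}^c_P(N,P)$, where $c=\dim P-\dim X$. Then $N\cong H^0(Y,\mathcal L)$.*

*Proof.* By Lemma 2.1 and flat base change, $X$ and $Y$ have a common open subscheme $V$ whose complement has codimension at least $2$ in $Y$. Its complement then also has codimension at least $2$ in $X$.

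Since $V$ is regular, $N|_V$ is a line bundle. Self-duality gives $N|_V\cong (N|_V)^{-1}\otimes\omega_{V/P}$. Thus $(N|_V)^2\cong\mathcal L^2|_V$.

Since $Y$ is regular, $\operatorname{Pic}V=\operatorname{Pic}Y$. This group has no $2$-torsion. Indeed, a line bundle with trivial square comes from a $\mu_2$-torsor, which is étale because $2$ is invertible. The closed fibre of $Y$ is a product of flag varieties, so it is geometrically simply connected. By proper base change the torsor comes from $\operatorname{Spec}P$, where every line bundle is trivial.

Hence $N|_V\cong\mathcal L|_V$. Both $N$ and $\mathcal L$ have depth at least $2$ along the complement of $V$. So

$$N=H^0(V,N)\cong H^0(V,\mathcal L)=H^0(Y,\mathcal L).\qquad∎$$

## 5. Proof of Theorem A

### 5.1 Hida theory

For $m\ge n$ and $v\mid p$, let $U_{m,v}\subset\mathrm{GL}_n(\mathcal O_v)$ be the subgroup defined by

$$g_{ab}\equiv0\bmod p^{m(a-b)}\quad(a>b),\qquad g_{aa}\equiv1\bmod p^m.$$

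Every eigenvalue $\zeta$ of an element satisfies $(\zeta-1)^n\equiv0\bmod p^m$, so this group is torsion-free. Hence $U_m=U^p\prod_{v\mid p} U_{m,v}$ is sufficiently small, and no auxiliary prime is needed.

Let $S_m$ be the module of $\mathcal O$-valued functions on $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U_m$. Put

$$T_m=\prod_{v\mid p}(1+p^m\mathcal O_v)^n,\qquad \Lambda=\mathcal O[[T_n]],\qquad\Lambda_m=\mathcal O[T_n/T_m].$$

The ring $\Lambda$ is a power series ring in $n[F^+:\mathbb Q]$ variables. We use the following standard facts, which also hold at the Taylor–Wiles levels below.

**(H1)** $M$ is finite free over $\Lambda$, and $M\otimes_\Lambda\Lambda_m=\operatorname{Hom}(S_m^{\rm ord},\mathcal O)$ [Ge, §2]. In particular, the eigensystems in the spaces $S_m^{\rm ord}\otimes\bar E$, which we call classical, are dense in each component of $\operatorname{Spec}\mathbb T$.

Our level groups differ slightly from those of [Ge]. They have Iwahori decompositions, and lie between two groups of [Ge] having the same ordinary forms. So they give the same ordinary forms too.

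**(H2)** There is a representation $r:G_F\to\mathrm{GL}_n(\mathbb T_{\mathfrak m})$ matching the unramified Hecke operators. For $v\mid p$, the torus action and class field theory give, after the usual cyclotomic twists, characters $\psi_{v,a}:G_v\to\mathbb T_{\mathfrak m}^\times$. At each classical point, $r|_{G_v}$ has a stable flag with quotients $\psi_{v,1},\dots,\psi_{v,n}$ ([Ge, §§2.7, 3.1], [Th15, Thm. 2.4]). By definition, $\chi_{v,a}=x\circ\psi_{v,a}$.

**(H3)** The ordinary part of an irreducible smooth $\bar E$-representation of $\mathrm{GL}_n(F_v)$ has dimension at most one. Indeed, it embeds in the Jacquet module. The Hecke characters there are, with multiplicity, among $\delta_B^{-1/2}w\theta$, $w\in S_n$, for some character $\theta$. The valuation of $\delta_B$ is regular, so at most one of these is unit-valued. Consequently $\mathbb T$ acts semisimply on $S_m^{\rm ord}\otimes\bar E$.

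**Lemma 5.1.** *The fibre of $M$ has dimension one at every minimal prime $\eta\subset\ker x$.*

*Proof.* For $v\nmid p$, the Swan conductor of $r_y$ is constant on $\operatorname{Spec}\mathbb T_{\mathfrak m}$, and $\dim r_y^{I_v}$ is upper semicontinuous. By (c), the closure of $\eta$ contains a classical point $y$ whose conductor exponents are all at least $a_v$.

As $\bar r$ is irreducible, the corresponding automorphic representation of $\mathrm{GL}_n/F$ is cuspidal. It comes from a unique automorphic representation of $G$ that is spherical at the inert places, and this has multiplicity one ([La, Thms. 5.4, 5.9], as used in [CEG+]).

Local–global compatibility and newvector theory show that the invariants at $v\nmid p$ have dimension at most one. By (H3), so does the ordinary part at $p$. Thus the fibre at $y$ has dimension at most one. Semicontinuity and the faithfulness of $M$ finish the proof. ∎

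### 5.2 Duality

We need a pairing for which the Hecke operators are self-adjoint. It comes from Gelfand's trick. Transposition is an anti-automorphism of $G$ over $\mathcal O_{F^+}$, and ${}^tg^{-1}=\bar g$.

**Lemma 5.2.** *Let $U$ be a sufficiently small level. Let $t\in G(\mathbb A_{F^+}^\infty)$ be diagonal, and suppose that $\sigma(g)=t^{-1}\,{}^tg\,t$ preserves $U$. Then*

$$\langle f,f'\rangle=\sum_{g\in G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U}f(g)f'(\bar g t)$$

*is a perfect pairing on the $\mathcal O$-valued forms of level $U$. Every operator $[UzU]$ with $z$ diagonal is self-adjoint for it.*

*Proof.* The map $g\mapsto\bar gt$ permutes the double cosets, so the pairing is perfect. Writing the sum as an integral shows that right translation by $z$ is adjoint to right translation by $t^{-1}\bar z^{-1}t=\sigma(z)$. So $[UzU]$ is adjoint to $[U\sigma(z)U]$. Finally, $\sigma$ fixes diagonal matrices. ∎

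At a split place, $\sigma(g)_{ab}=g_{ba}t_b/t_a$. So the lemma applies with the following local components of $t$:

* $\operatorname{diag}(p^{m(n-1)},\dots,p^m,1)$ for $U_{m,v}$;
* $\operatorname{diag}(\varpi_v^{a_v},\dots,\varpi_v^{a_v},1)$ at the other places of $\Sigma$;
* $\operatorname{diag}(\varpi_v1_{n-j},1_j)$ for the parahoric of type $(n-j,j)$, or for a subgroup defined by a condition on the determinant of its lower block modulo $\varpi_v$;
* $1$ for $G(\mathcal O_v)$.

### 5.3 Patching

We recall the Taylor–Wiles–Kisin construction for Hida families ([Ge, §4], [Th12, §§4, 5, 8], with the correction in [Th17, §7]). We frame at all of $\Sigma$ and use unrestricted local lifting rings. The choice of Taylor–Wiles primes does not depend on the local conditions at framed places.

There is an integer $q$ with the following property. For each $N\geq1$ there is a set of $q$ split places, with level groups of the third kind above and diamond group $\Delta_N$. The Hida module at this level has a direct summand $M_N$ that is finite free over $\Lambda[\Delta_N]$, with coinvariants $M_{\mathfrak m}$. This summand is cut out by an idempotent in the commutative algebra generated by certain Hecke operators of diagonal matrices.

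For $v\mid p$, let $R_v$ classify a framed lift of $\bar r|_{G_v}$ together with lifts of the $n$ residual characters. For the other $v\in\Sigma$, let $R_v$ be the framed lifting ring. Put

$$R_\infty=\Big(\widehat\bigotimes_{v\in\Sigma}R_v\Big)[[z_1,\dots,z_g]],\qquad g=q-[F^+:\mathbb Q]\frac{n(n-1)}2,$$

$$S_\infty=\Lambda[[w_1,\dots,w_{q+n^2|\Sigma|}]],\qquad\mathfrak a=(w_i).$$

Patching gives a map $S_\infty\to R_\infty$, a surjection $R_\infty\to\mathbb T_{\mathfrak m}$, and an $R_\infty$-module $M_\infty$ such that:

* $M_\infty$ is finite free over $S_\infty$, and $M_\infty/\mathfrak a\cong M_{\mathfrak m}$;
* for every open ideal $\mathfrak c\subset S_\infty$, there are arbitrarily large $N$ with $M_\infty/\mathfrak c\cong M_N^\square/\mathfrak c$, where $\square$ denotes adjoining the framing variables. The ring $R_\infty$ acts on $M_N^\square$ through its framed Hecke algebra.

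We need two further properties.

*Support.* Let $Y_\infty$ be the projective $R_\infty$-scheme of stable flags at all $v\mid p$ whose quotients are the universal characters. Let $I$ be the ideal of its scheme-theoretic image. By (H2), $I$ vanishes at every classical point of every Taylor–Wiles level, for any framing. By (H1) and (H3), $I$ kills each $M_N^\square$. So it kills $M_\infty$.

*Self-duality.* By Lemma 5.2, $M_N\otimes_\Lambda\Lambda_m$ is isomorphic to its $\mathcal O$-dual as a Hecke module. Over the group ring $\Lambda_m[\Delta_N]$, the $\mathcal O$-dual and the group ring dual are naturally isomorphic. After base change, each $M_\infty/\mathfrak c$ has a perfect $S_\infty/\mathfrak c$-bilinear pairing for which $R_\infty$ is self-adjoint. These pairings form an inverse system of nonempty finite sets. Its limit is nonempty, so

$$M_\infty\cong\operatorname{Hom}_{S_\infty}(M_\infty,S_\infty)\quad\text{as }R_\infty\text{-modules}.$$

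### 5.4 End of the proof

Let $P$, $\hat S$ and $\hat M$ be the completions of $R_\infty$, $S_\infty$ and $M_\infty$ at $x$. Put $A=\mathcal O$ if $k=\mathbb F$, and $A=E$ if $k=E$. In the second case, the completions of the local lifting rings are the lifting rings of the characteristic zero representations [Ki, §2.3].

By (b), the factors of $P$ at $v\nmid p$ are power series rings over $A$ in $n^2$ variables. By (a) and (b), Proposition 3.1 applies at $v\mid p$. So $Y=Y_\infty\otimes P$ is of the kind considered in §4. Its dimension is

$$\dim A+n^2|\Sigma|+[F^+:\mathbb Q]\frac{n(n+1)}2+g=\dim A+n^2|\Sigma|+n[F^+:\mathbb Q]+q=\dim\hat S.$$

Scheme-theoretic image commutes with flat base change, so $\hat M$ is a module on the image $X$ of $Y$. It is a nonzero direct summand of $M_\infty\otimes_{S_\infty}\hat S$, hence free over $\hat S$. It is therefore maximal Cohen–Macaulay on $X$.

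By Lemma 5.1 and faithful flatness of completion, some fibre of $\hat M$ has dimension one. Since $X$ is integral, the generic rank is one.

Finally,

$$\hat M\cong\operatorname{Hom}_{\hat S}(\hat M,\hat S)\cong\operatorname{Ext}_P^c(\hat M,P).$$

The second isomorphism holds because, by local duality, both modules are Matlis dual to the top local cohomology of $\hat M$.

Proposition 4.1 now gives

$$\hat M\cong H^0(Y,\mathcal L)=\Big(\bigotimes_{v\mid p}\mathcal M_v\Big)\otimes P.$$

The $w_i$ form a regular sequence on $\hat M$, and the quotient is the completion of $M$ at $x$. This is the structural assertion.

The fibre at $x$ is computed by Theorem 2.2. For $\beta=e_b-e_a\in\Phi_L^+$ we have

$$\langle\lambda,\beta^\vee\rangle=d_v(b-a),\qquad\langle\rho_L,\beta^\vee\rangle=\#\{c:a<c\le b,\ \chi_{v,c}=\chi_{v,a}\}.$$

So (2) gives (1). The module $M$ is faithful and has generic multiplicity one near $x$. It is therefore free at $x$ exactly when (1) equals $1$. ∎

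## 6. Proof of Theorem B

This section is independent of §§2–5 and uses the notation of §1.3. Coefficients are in a sufficiently large $E$.

We have $\dim H^1(\mathbb Q,\operatorname{ad}^0\rho)=2$ [BD16, Lemma 3.2], so $\dim H^1(\mathbb Q,\operatorname{ad}\rho)=3$. The global Euler characteristic formula gives $H^2=0$. So $P$ is a power series ring in four variables.

The ring $\mathcal T$ is reduced and finite free over the weight ring $E[[X]]$. It carries a deformation $V=\mathcal T^2$ of $\rho$, with $\det(\tau\mid V)=1+X$ [BMP, §5.2].

The operators $U_\ell$ for $\ell\mid N$ may be omitted without changing $\mathcal T$ or $\mathcal H$. Indeed, no eigenvalue of Frobenius on $\operatorname{ad}\rho$ equals $\ell$. So every deformation has trivial monodromy at $\ell$, and inertia acts through the finite group $\rho(I_\ell)$. Every family through $f_\alpha$ is therefore new of level $N$. Its $U_\ell$-eigenvalue is the trace of Frobenius on the inertia coinvariants, which is an average of traces.

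It follows that $P\to\mathcal T$, $U\mapsto U_p$, is surjective. At each generic point of $\mathcal T$, the matrix $Z$ has rank at most one by ordinarity, and is nonzero because $X\ne0$. So we have a surjection

$$R:=P/I_2(Z)\twoheadrightarrow\mathcal T .$$

We use the following facts [Ei, §A2.6]. The minors of a $2\times4$ matrix with entries in the maximal ideal of a regular local ring have codimension at most $3$. If the codimension is $3$, the quotient ring is Cohen–Macaulay with Betti numbers $1,6,8,3$, and the cokernel of the matrix is Cohen–Macaulay. The same holds for a matrix of linear forms, and the quotient then has multiplicity $4$.

### 6.1 A lower bound

Write $*$ for the $E[[X]]$-dual, and put $\omega=\mathcal T^*$. Ohta's theorem ([Oh]; see [BMP, §7]) gives an exact sequence

$$0\to\mathcal T\to\mathcal H\to\omega\to0,\tag{3}$$

in which the submodule consists of the inertia invariants at $p$. We normalize the Galois action so that $\mathcal H$ is generically dual to $V$.

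The map $\mathcal T[G_{\mathbb Q}]\to\operatorname{End}V$ is surjective, and $\mathcal H$ is torsion-free. By Morita equivalence, $\mathcal H=\operatorname{Hom}_{\mathcal T}(V,J)$ for a torsion-free module $J$ of generic rank one. Since $\rho$ is odd, $\mathcal H^\pm\cong J$. The image of $1$ in (3) is an inertia-invariant map $\nu:V\to J$. Generically it factors through the unramified quotient, so $\nu Z=0$.

Let $r$ and $t$ be the minimal numbers of generators of $J$ and $\omega$. Thus $t$ is the Cohen–Macaulay type of $\mathcal T$. Let $j\le2$ be the rank of $\nu$ modulo $\mathfrak m_{\mathcal T}$.

**Lemma 6.1.** *We have $r=\lceil t/2\rceil$, $t\geq3$ and $j=2$. The multiplicity of $\mathcal T$ is at least $4$.*

*Proof.* The sequence (3) gives $2r-1\le t\le2r$. Its dual is

$$0\to\mathcal T\to V\otimes J^*\to\omega\to0,$$

so $J^*$ also needs $\lceil t/2\rceil=r$ generators. The surjection here is $\nu\otimes1$ followed by the natural pairing $J\otimes J^*\to\omega$. Hence $t\le jr$.

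Suppose $r=1$. Then $J\cong\mathcal T$ and $j=1$, so $\nu$ is surjective. On the span of $f(q)$ and $f(q^p)$, the operators $T_\ell$ act by scalars, while $U_p-\alpha$ is a nonzero nilpotent. This gives a map $\mathcal T\to E[\varepsilon]$ under which $V$ becomes the trivial deformation and $U_p\mapsto\alpha+\varepsilon$. As $\rho(\phi)=\alpha$, the relation $\nu Z=0$ gives $\varepsilon\nu=0$. This contradicts surjectivity.

So $r\ge2$ and $t\ge3$, and $2r-1\le jr$ forces $j=2$. Finally, choose a minimal reduction $y$ of $\mathfrak m_{\mathcal T}$. The multiplicity of $\mathcal T$ is the length of $\mathcal T/y$. The socle of this ring has dimension $t$ and lies in its maximal ideal. So the length is at least $t+1$. ∎

### 6.2 $R=\mathcal T$ when $\bar\rho$ is absolutely irreducible

Since $\bar\rho$ is unramified at $p$, its splitting field is linearly disjoint from $\mathbb Q(\zeta_p)$. So the Taylor–Wiles hypotheses of [Ki, §3.2] hold, including the extra condition for $p=5$.

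Let $\Sigma$ be the set of primes dividing $Np$. Let $\Gamma$ be the Galois group of the maximal abelian pro-$p$ extension of $\mathbb Q$ unramified outside $\Sigma$. Since $p$ is odd, every deformation unramified outside $\Sigma$ is uniquely the twist of one with determinant $\det\rho$ by a character of $\Gamma$.

Patch the ordinary cohomology of modular curves, localized at $\bar\rho$ and $U_p=\bar\alpha$. At a Taylor–Wiles level, first twist the representation and $U_p$ by the inverse square root of the Taylor–Wiles part of the nebentypus. With the count of generators in [Ki, Prop. 3.2.5], we obtain

$$R_\infty=\Big(\widehat\bigotimes_{\ell\in\Sigma}R_\ell^{\square,\det\rho}\Big)\,\widehat\otimes\,\mathcal O[[\Gamma]]\,[[U-\alpha,z_1,\dots,z_{q+|\Sigma|-2}]]$$

and an $R_\infty$-module $M_\infty$, finite free over $S_\infty=\mathcal O[[X,w_1,\dots,w_{q+4|\Sigma|-1}]]$. Put $\mathfrak a=(w_i)$, and use hats for completions at $f_\alpha$. Then $\hat M_\infty/\mathfrak a=\mathcal H$, and $\hat R_\infty/\mathfrak a$ surjects onto $P$.

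The matrix $Z$ is defined over $R_\infty$. Its minors vanish in the reduced Hecke algebras at all Taylor–Wiles levels, so they kill $M_\infty$.

Since $\rho$ has finite image, $H^2(G_\ell,\operatorname{ad}\rho)=0$ for all $\ell$. Hence $\hat R_\infty$ is regular, of dimension

$$(3|\Sigma|+3)+2+(q+|\Sigma|-2)=\dim\hat S_\infty+3.$$

As $\rho|_{G_p}$ is scalar, evaluation at $(\phi,\tau)$ identifies $Z^1(G_p,\operatorname{ad}^0\rho)$ with $\mathfrak{sl}_2^2$. The variable $U$ and the cyclotomic twist move the traces of the two blocks of $Z$ independently. So the eight entries of $Z$ are part of a regular system of parameters.

Therefore $D=\hat R_\infty/I_2(Z)$ is a Cohen–Macaulay domain of dimension $\dim\hat S_\infty$, regular wherever $Z\ne0$. In particular $D[1/X]$ is regular.

The module $\hat M_\infty$ is maximal Cohen–Macaulay over $D$, hence faithful. So $D$ is finite over $\hat S_\infty$, and it is free because it is Cohen–Macaulay. Thus $D/\mathfrak a$ has no $X$-torsion. Also $\hat M_\infty[1/X]$ is projective of positive rank over $D[1/X]$. It follows that $D/\mathfrak a$ acts faithfully on $\mathcal H$. This action factors through

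$$D/\mathfrak a\twoheadrightarrow R\twoheadrightarrow\mathcal T,$$

so $R=\mathcal T$.

### 6.3 $R=\mathcal T$ in the remaining case

If the projective image of $\rho$ contains a Klein four-group, then the image contains two anticommuting elements, and $\bar\rho$ is absolutely irreducible. So we may assume that $\rho$ is dihedral, with exactly one of real or complex multiplication.

**Lemma 6.2.** *The function $c\mapsto\det[c(\tau),c(\phi)]$ is not identically zero on the plane $H^1(\mathbb Q,\operatorname{ad}^0\rho)$.*

*Proof.* Choose a dihedral basis, and put

$$w_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad w_2=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad w_3=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$

Let $L=(L_j)$ and $M=(M_{ij})$ be the matrices of $p$-adic logarithms of units and $p$-units in [BMP, §3.2]. By Poitou–Tate duality, the pairs $(c(\tau),c(\phi))$ are exactly the pairs $(b,\pm Mb)$ with $Lb=0$. The sign depends only on the normalization of the reciprocity map.

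By [BMP, Lemma 3.6 and §4.3.2], $M_{12}=M_{21}=M_{23}=M_{32}=0$. Also $L_1=L_3=0$ in the real case, and $L_2=0$ in the complex case. In each case the remaining entries are linearly independent over $\bar{\mathbb Q}$.

In the real case take $b=w_3$. Then $[b,Mb]=-M_{13}w_2$, which is invertible.

In the complex case put $b_0=L_3w_1-L_1w_3$, and write $(M-M_{22})b_0=a_1w_1+a_3w_3$. The matrix

$$\begin{pmatrix}L_1&L_3\\ M_{11}-M_{22}&M_{13}\\ M_{31}&M_{33}-M_{22}\end{pmatrix}$$

has $\bar{\mathbb Q}$-linearly independent entries. It has rank two by Roy's strong six exponentials theorem [BMP, Prop. 2.3]; compare [BD21]. So $(a_1,a_3)\ne(0,0)$. For $b=sw_2+b_0$ we compute

$$[b,Mb]=2s(a_1w_1-a_3w_3)+(L_1a_1+L_3a_3)w_2 .$$

Its determinant is $4s^2a_1a_3-(L_1a_1+L_3a_3)^2$. Since $L_1L_3\neq0$, this is a nonzero polynomial in $s$. ∎

A tangent vector of $P$ is a pair $(c,u)$, with $c\in H^1(\mathbb Q,\operatorname{ad}\rho)$ and $u$ a scalar. The linear part of $Z$ is

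$$Z_1(c,u)=\big(\alpha c(\phi)-u\ \big|\ c(\tau)\big).$$

Suppose this has rank at most one. Then $c(\phi)$ and $c(\tau)$ preserve a common line. By Lemma 6.2, the traceless part of $c$ lies in a finite union of lines. Given the traceless part, the equations $\det c(\tau)=0$ and $\det(\alpha c(\phi)-u)=0$ leave finitely many choices of $(\operatorname{tr}c,u)$.

So $I_2(Z_1)$ has codimension $3$. Hence $\operatorname{gr}P/I_2(Z_1)$ is Cohen–Macaulay of dimension one and multiplicity $4$. There are surjections

$$\operatorname{gr}P/I_2(Z_1)\twoheadrightarrow\operatorname{gr}R\twoheadrightarrow\operatorname{gr}\mathcal T .$$

By Lemma 6.1, the last ring has dimension one and multiplicity at least $4$. The kernel of the composite therefore has finite length, and so it is zero. Thus $R=\mathcal T$.

### 6.4 Consequences

*Part 1.* We now know that $I_2(Z)$ has codimension $3$. It lies in $\mathfrak m_P^2$. So $\mathcal T$ has embedding dimension $4$ and type $t=3$.

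*Part 2.* Lemma 6.1 gives $r=j=2$. So $\nu$ induces a surjection $\operatorname{coker}Z\to J$. Both modules are torsion-free of generic rank one, so it is an isomorphism. The fibre of $\mathcal H=\operatorname{Hom}(V,J)$ is then $\rho^\vee\oplus\rho^\vee$ in our normalization.

If (3) split, there would be a surjection $J^2\to\mathcal T$, and hence a surjection $J\to\mathcal T$ because $\mathcal T$ is local. By rank it would be an isomorphism, contradicting $r=2$.

*Part 3.* By Hida duality [BMP, §6.2], the generalized eigenspace is dual to $\mathcal T/X$. Its forms killed by $\mathfrak m_{\mathcal T}^2$ and with $a_1=0$ make up the tangent space of $\mathcal T/X$. By part 1, this is the tangent space of $P/X$, namely $\{(c,u):\operatorname{tr}c=0\}$. The coefficient $a_p$ is $u$, and the assertion follows.

*Part 4.* The ring $\mathcal T/X$ has embedding dimension $3$, so its length is at least $4$. Equality holds exactly when the six minors of $Z_1$, restricted to $\operatorname{tr}c=0$, span all quadrics in three variables. By the determinantal facts above, this happens exactly when they have no common nonzero root over $\bar E$.

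Such a root has $c\neq0$. It amounts to a traceless class $c$ and a line $V^+$ that is preserved by $c(G_p)$ and contains the image of $c(\tau)$. This is the definition of a nonzero class in $\mathrm{Sel}(\operatorname{ad}^0\rho,V^+)$. For forms with real multiplication these groups vanish unconditionally [BMP, Prop. 3.7, Lemma 4.6, §4.3.2]. ∎
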